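# Homomorphisms and isomorphisms of Fourier algebras without norm restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ and $H$ be locally compact groups. If $H$ is connected, we prove that every nonzero algebra homomorphism $A(G)\to B(H)$ is induced by an affine or anti-affine map. For arbitrary $G$ and $H$, we prove that every algebra isomorphism $A(G)\to A(H)$ is induced by a locally affine or anti-affine homeomorphism. The same holds for Feichtinger's algebra $S_0$ under pointwise multiplication. No amenability, complete boundedness or norm bound is assumed. We also show that Cohen's piecewise affine description fails for general homomorphisms, even for compact $G$ and with anti-affine pieces allowed.

## 1. Introduction

Groups are locally compact, group homomorphisms are continuous, and $G_0$ is the identity component of $G$. A map on a coset $xH_1$ is *affine* if it has the form $xh\mapsto g\theta(h)$ with $\theta$ a homomorphism. It is *anti-affine* if instead $\theta$ is an anti-homomorphism.

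A map is *piecewise affine* if its domain is a finite union of sets from the ring generated by the open cosets, on each of which it agrees with an affine map defined on an open coset. It is *mixed piecewise affine* if anti-affine pieces are also allowed [AEK].

Every algebra homomorphism $\Phi:A(G)\to B(H)$ has the form $\Phi u=1_Y\cdot(u\circ\alpha)$, with $Y\subset H$ open and $\alpha:Y\to G$ continuous. The *homomorphism problem* asks which maps $\alpha$ occur. The *isomorphism problem* asks what the algebra $A(G)$ remembers about $G$.

### Previous results

- Cohen [C], extending Beurling and Helson [BH], showed that for abelian groups exactly the piecewise affine maps occur. Host [Ho] extended this to virtually abelian $G$ and arbitrary $H$.
- Walter [W] showed that an *isometric* isomorphism $A(G)\cong A(H)$ forces $G\cong H$. Pham [P] described the *contractive* homomorphisms.
- Ilie and Spronk [IS] (see also Daws [D]) extended Cohen's theorem to *completely bounded* homomorphisms with $G$ *amenable*.
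- Kuznetsova and Roydor [KR] obtained Walter's conclusion when $\|\mathrm{id}_{M_2}\otimes\Phi\|<\sqrt{3/2}$, or when $\|\Phi\|\|\Phi^{-1}\|$ is sufficiently close to $1$.
- Spronk [S, Theorem 3.7] showed that $S_0(G)$ determines $G$ if *both* the pointwise product and convolution are preserved.

The general homomorphism problem is recorded as open in [SST]. To my knowledge, even the homomorphisms $A(SU(2))\to A(\mathbb T)$ had not been determined.

### New results

**Theorem A.** *Let $G$ be arbitrary and $H$ connected. The nonzero algebra homomorphisms $A(G)\to B(H)$ are exactly the maps*
$$\Phi u(h)=u(g\theta(h)),$$
*where $g\in G$ and $\theta:H\to G$ is a homomorphism or an anti-homomorphism. In particular, they are all contractive.*

**Theorem B.** *Let $G$ and $H$ be arbitrary. Let $\Phi$ be an isomorphism $A(G)\to A(H)$, or $S_0(G)\to S_0(H)$, of algebras under pointwise multiplication. Then $\Phi u=u\circ\alpha$ for a homeomorphism $\alpha:H\to G$ with the following property:*

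$(\ast)$ *every point of $H$ lies in a coset of an open subgroup on which $\alpha$ is affine or anti-affine.*

*In particular, $G$ and $H$ have topologically isomorphic open subgroups.*

**Corollary C.**

1. *A connected group is determined by either of the pointwise algebras $A(G)$ and $S_0(G)$. Every isomorphism between Fourier algebras of connected groups is isometric.*
2. *Suppose $H/H_0$ is compact, for example $H$ compact. The isomorphisms $A(G)\to A(H)$ are exactly the compositions with homeomorphisms that are affine or anti-affine on each left coset of some open subgroup of finite index.*
3. *For arbitrary groups, $S_0(G)\cong S_0(H)$ as pointwise algebras if and only if some homeomorphism $H\to G$ satisfies $(\ast)$.*

The next theorem shows that these results do not extend to a global piecewise description for all amenable groups.

**Theorem D.**

1. *There is a countable, locally finite, two-step nilpotent group $G$ such that $A(G)$ has an automorphism not induced by a mixed piecewise affine map.*
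2. *There are a compact metrizable group $G$, a discrete group $H$, and a homomorphism $A(G)\to B(H)$ not induced by a mixed piecewise affine map.*

We do not classify all homomorphisms when $H$ is disconnected.

Theorem A is proved by rescaling at high frequency, where a Lie group resembles a Heisenberg group. For Theorem B we study the graph of $\alpha$, following Cohen, Host and Ilie–Spronk. Complete boundedness is replaced by an inequality of Haagerup and Pisier that holds for all bounded maps between C\*-algebras.

## 2. Preliminaries

We use the following known facts.

**(F1)** [E] The algebra $A(G)$ is regular, has spectrum $G$ and dual $VN(G)$, and is an ideal of $B(G)$. Translations and inversion are isometries. Composition with a homomorphism is contractive between Fourier–Stieltjes algebras. A continuous pointwise limit of functions of $B(G)$-norm at most $C$ has norm at most $C$.

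**(F2)** [He] Restriction $A(G)\to A(G')$ to a closed subgroup is a quotient map.

**(F3)** [S] The algebra $S_0(G)\subset A(G)$ is a Banach algebra with spectrum $G$, containing all compactly supported elements of $A(G)$. For an open subgroup $G_1$ there is a natural algebra isomorphism $S_0(G)\cong\ell^1(G/G_1;S_0(G_1))$ (Corollary 2.6). Averaging over a closed normal subgroup $N$ maps $S_0(G)$ into $S_0(G/N)$ (Theorem 3.6).

**(F4)** A connected group is the projective limit of its Lie quotients [MZ]. For any $G$ and any identity neighbourhood $V$, there are a compact subgroup $M\subset V$, a simply connected Lie group $L$, and an open homomorphism $j:L\times M\to G$ with discrete kernel and $j(e,m)=m$. This is Iwasawa's local splitting theorem; see [HK]. We call $j$ a *splitting*.

**(F5)** [BH] A continuous $\psi:\mathbb R\to\mathbb R$ with $\sup_{\lambda\in\mathbb R}\|e^{i\lambda\psi}\|_{B(\mathbb R)}<\infty$ is affine.

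Let $U\subset H$ be open. Call a continuous map $\alpha:U\to G$ a *Fourier map* if, for every $u\in A(G)$, the function $u\circ\alpha$ agrees near each point with an element of $A(H)$. If $\chi\in A(H)$ has compact support in $U$, then
$$u\longmapsto\chi\cdot(u\circ\alpha)$$
is bounded from $A(G)$ to $A(H)$, by regularity and the closed graph theorem.

Being Fourier is a local property and is preserved by composition. Affine and anti-affine maps are Fourier. By (F3), so are local inverses of open homomorphisms with discrete kernel. By (F2), a Fourier map with values in a closed subgroup is Fourier as a map into that subgroup. The maps $\alpha$ underlying Theorems A and B are Fourier, by (F1) and (F3).

A *local homomorphism* is a continuous map $\theta$, defined near $e$, with $\theta(st)=\theta(s)\theta(t)$ for $s,t$ near $e$. Call a continuous map $\beta$ between groups *straight* if $t\mapsto\beta(x)^{-1}\beta(x\gamma(t))$ is a one-parameter subgroup for every $x$ and every one-parameter subgroup $\gamma$. Affine and anti-affine maps are straight.

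**Lemma 2.1.**

(a) *Two straight maps on a connected Lie group that agree on a nonempty open set are equal.*

(b) *A straight map that is a local homomorphism is a homomorphism on an open subgroup. The same holds for anti-homomorphisms.*

*Proof.* (a) If the maps agree near $y$, they agree at all points $y\exp X$. Hence the interior of their coincidence set is closed.

(b) Suppose $\beta(xy)=\beta(x)\beta(y)$ for $x,y\in V$, and take a splitting with $M\subset V$. The germ of $\beta j(\cdot,e)$ extends to a homomorphism $\theta$ on the simply connected group $L$. For $l$ near $e$ and all $m\in M$,
$$\beta j(l,m)=\theta(l)\beta(m)=\beta(m)\theta(l).$$
By (a), this holds for all $l$. So $\beta$ is a homomorphism on $j(L\times M)$. For anti-homomorphisms, compose with inversion. ∎

## 3. Connected groups

### 3.1. A finite form of the Beurling–Helson theorem

Write $\Delta_h\phi(x)=\phi(x+h)+\phi(x-h)-2\phi(x)$. We need an elementary observation about continuous functions with values in a Euclidean space.

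**(I)** *If $|\Delta_h\phi(x)|\le\delta$ whenever $[x-h,x+h]\subset[a,b]$, then on $[a,b]$ the function $\phi$ is within $\delta$ of its affine interpolant at $a,b$.*

To see this, subtract the interpolant and let $|\phi|$ attain its maximum $m$ at $x$. Taking $h$ to be the distance from $x$ to the nearer endpoint gives $2m\le m+\delta$.

**Lemma 3.1.** *For every $C$ there is $C'$ with the following property. Let $\phi:[-1,1]\to\mathbb R$ be continuous, and suppose that for each $|\lambda|\le1$ the function $e^{i\lambda\phi}$ has an extension of $B(\mathbb R)$-norm at most $C$. Then $|\Delta_{1/2}\phi(0)|\le C'$.*

*Proof.* Otherwise choose such functions $\phi_n$ with $|\Delta_{1/2}\phi_n(0)|\ge n^3$. The identity
$$\Delta_{nh}\phi(0)=\sum_{|j|<n}(n-|j|)\Delta_h\phi(jh)$$
gives a point $|x|\le1/2$ with $|\Delta_{1/(2n)}\phi_n(x)|\ge n$. Let $(x_n,h_n)$ minimize $h/(1-|x|)$ on the compact set
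$$\{(x,h):h\ge0,\ |x|+h\le1,\ |\Delta_h\phi_n(x)|\ge n\}.$$
The minimum is at most $1/n$. For $|t|\le n$, let $\psi_n(t)$ be $\phi_n(x_n+h_nt)/n$ minus an affine function, chosen so that $\psi_n(0)=\psi_n(1)=0$. Minimality gives
$$|\Delta_1\psi_n(0)|\ge1,\qquad |\Delta_h\psi_n(t)|\le1\quad(|t|\le n/2,\ 0\le h\le1/2).$$
The second inequality bounds $\psi_n$ at each half-integer. By (I), the sequence is locally uniformly bounded. For $|\lambda|\le n$, the function $e^{i\lambda\psi_n}$ has an extension of norm at most $C$.

We claim that the sequence is locally equicontinuous. If not, after passing to a subsequence there are bounded $t_n$, numbers $\delta_n\to0$, and $\eta>0$ with $|\psi_n(t_n+\delta_n)-\psi_n(t_n)|\ge\eta$. Let $\Lambda$ be the additive group of real null sequences, with the discrete topology. For a free ultrafilter $\mathcal U$, put
$$\Psi(s)=\lim_{\mathcal U}\big(\psi_n(t_n+s_n)-\psi_n(t_n)\big),\qquad s\in\Lambda.$$
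This function is bounded. By the intermediate value theorem, its range contains a nontrivial interval. By (F1), $\|e^{i\lambda\Psi}\|_{B(\Lambda)}\le C$ for all real $\lambda$. Hence composition with $\Psi$ maps $A(\mathbb R)$ into $B(\Lambda)$, and Cohen's theorem makes $\Psi$ piecewise affine.

However, a bounded piecewise affine real function has finite range. After subdivision, each piece is a coset $Z$ minus finitely many subcosets of infinite index, and the function agrees there with an affine map on $Z$. Finitely many subcosets of infinite index cannot cover $Z$, by B. H. Neumann's lemma. So every element of $Z-Z$ is a difference of two points of the piece. The linear part of the affine map is therefore bounded, hence zero. This contradiction proves the claim.

A subsequence of $(\psi_n)$ now converges locally uniformly to a continuous $\psi$ with $\|e^{i\lambda\psi}\|_{B(\mathbb R)}\le C$ for all $\lambda$ and $|\Delta_1\psi(0)|\ge1$. This contradicts (F5). ∎

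### 3.2. Test functions on a Lie group

Let $G$ be a Lie group, and fix a Euclidean norm on its Lie algebra $\mathfrak g$. We write $|E|$ for the left Haar measure of a set $E$.

**Lemma 3.2.** *There is $C_1$ such that, for all sufficiently small $r>0$ and all $\ell\in\mathfrak g^*$ with $|\ell|\le r^{-2}$, some $u\in A(G)$ satisfies*
$$\|u\|\le C_1,\qquad u(\exp X)=e^{i\ell(X)}\quad(|X|\le r).$$

*Proof.* Put $N_r=\exp\{X:|X|\le r\}$. For $x=\exp rX\in N_{3r}$ and $y=\exp rY\in N_r$, the Campbell–Hausdorff formula gives
$$e^{i\ell(\log(xy^{-1}))}=e^{ir\ell(X)}e^{-ir\ell(Y)}e^{ir^2\ell(\Theta(r,X,Y))},$$
with $\Theta$ smooth. Each derivative in $(X,Y)$ of the last factor is bounded on bounded sets, uniformly in $r$ and $\ell$. Multiplying that factor by a fixed cutoff and expanding in a Fourier series, we obtain on $N_{3r}\times N_r$
$$e^{i\ell(\log(xy^{-1}))}=\sum_pc_pa_p(x)b_p(y),$$
where $|a_p|=1_{N_{3r}}$, $|b_p|=1_{N_r}$, and $\sum|c_p|$ is uniformly bounded. Set
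$$u(g)=|N_r|^{-1}\sum_pc_p\int a_p(gy)b_p(y)\,dy.$$
Since $N_rN_r\subset N_{3r}$, this has the required values. Its norm is at most $(|N_{3r}|/|N_r|)^{1/2}\sum|c_p|$. ∎

For $\ell\in\mathfrak g^*$, define unitaries on $L^2(\mathfrak g)$ by
$$U_\ell(X)\xi(Y)=e^{i\ell([X,Y])/2}\xi(Y-X).$$
They satisfy $U_\ell(X)U_\ell(X')=e^{i\ell([X,X'])/2}U_\ell(X+X')$.

**Lemma 3.3.** *For $\xi,\eta\in C_c(\mathfrak g)$ there are $u_\varepsilon\in A(G)$ such that $\limsup_{\varepsilon\to0}\|u_\varepsilon\|\le\|\xi\|_2\|\eta\|_2$ and, locally uniformly in $X$,*
$$e^{-i\ell(X)/\varepsilon}u_\varepsilon(\exp\varepsilon X)\longrightarrow\langle U_\ell(X)\xi,\eta\rangle.$$

*Proof.* Normalize Haar measure to have density $1$ at $0$ in the exponential chart. In that chart put
$$\xi_\varepsilon(\exp\varepsilon Y)=\varepsilon^{-\dim G/2}e^{-i\ell(Y)/\varepsilon}\xi(Y),$$
and define $\eta_\varepsilon$ likewise. Let $u_\varepsilon=\langle\lambda(\cdot)\xi_\varepsilon,\eta_\varepsilon\rangle$. Both assertions follow by changing variables and using
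$$\exp(-\varepsilon X)\exp(\varepsilon Y)=\exp\varepsilon\big(Y-X-\tfrac\varepsilon2[X,Y]+O(\varepsilon^2)\big).\qquad∎$$

### 3.3. Curves

**Proposition 3.4.** *Every Fourier map $\alpha$ from an open interval into a Lie group has the form $\alpha(t)=g\exp tX$.*

*Proof.* The assertion is local. After shrinking the interval and translating, we may assume that $\alpha$ takes values in a small exponential chart and that each $u\circ\alpha$ has an extension of $B(\mathbb R)$-norm at most $C\|u\|$. Put $\phi=\log\alpha$.

*Regularity.* Fix $t$ and a small $h>0$. Set
$$\psi(s)=\log\big(\alpha(t)^{-1}\alpha(t+s)\big),\qquad r=\max_{|s|\le2h}|\psi(s)|.$$
If $r>0$, Lemma 3.2 shows that Lemma 3.1 applies, with constant $CC_1$, to $\tau\mapsto r^{-2}\ell(\psi(2h\tau))$ for every unit $\ell$. Hence $|\psi(h)+\psi(-h)|\le C'r^2$, which is trivial if $r=0$. Taylor's formula for the change of chart now gives
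$$|\Delta_h\phi(t)|\le C_2\big(\operatorname{diam}\phi([t-2h,t+2h])\big)^2.\tag{3.1}$$

Let $t$ range over a compact subinterval, and put
$$\rho_k=\operatorname{diam}\phi([t-2^{-k}h_0,t+2^{-k}h_0]).$$
By (3.1) and (I),
$$\rho_{k+1}\le\tfrac12\rho_k+2C_2\rho_{k-1}^2\qquad(k\ge1).$$
Put $a=1/(27C_2)$, and choose $h_0$ so that $\rho_0\le2a/3$ for all these $t$. Induction gives $\rho_k\le a(2/3)^k$. Substituting this back yields
$$2^{k+1}\rho_{k+1}\le2^k\rho_k+O((8/9)^k).$$
Thus $\phi$ is locally Lipschitz. Then (3.1) gives $\Delta_h\phi=O(h^2)$ locally uniformly. So the distribution $\phi''$ is locally bounded, and $\phi'$ is locally Lipschitz.

*Vanishing of the acceleration.* Let $t$ be a point where $\phi'$ is differentiable. With $\psi$ as above, write $\psi'(s)=X+2sQ+o(s)$. The left logarithmic derivative of $\alpha$ at $t+s$ is
$$\psi'(s)-\tfrac12[\psi(s),\psi'(s)]+O(s^2)=X+2sQ+o(s).$$
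That derivative is locally Lipschitz, so it suffices to prove $Q=0$.

Apply Lemma 3.3 with a unit vector $\xi=\eta$. For each real $\tau$,
$$e^{-i\tau\ell(X)/\varepsilon}u_\varepsilon\big(\alpha(t)^{-1}\alpha(t+\varepsilon\tau)\big)\longrightarrow e^{i\tau^2\ell(Q)}\langle U_\ell(\tau X)\xi,\xi\rangle.$$
By (F1), the limit has $B(\mathbb R)$-norm at most $C$.

The group $U_\ell(\tau X)$ has almost invariant unit vectors in $C_c(\mathfrak g)$. This is clear if $X=0$. Otherwise choose a linear form $f$ with $f(X)=1$. Multiplication by $e^{if(Y)\ell([X,Y])/2}$ then intertwines translation by $\tau X$ with $U_\ell(\tau X)$.

It follows that $e^{i\tau^2\ell(Q)}\in B(\mathbb R)$. Elements of $B(\mathbb R)$ are uniformly continuous, so $\ell(Q)=0$. This holds for all $\ell$, so $Q=0$. ∎

### 3.4. The Lie bracket

For $a\in\mathbb R$, an *$a$-system* is a strongly continuous family of unitaries on a nonzero Hilbert space satisfying
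$$U(x,y)U(x',y')=e^{ia(xy'-yx')/2}U(x+x',y+y').$$
Write $U(f)=\iint f(x,y)U(x,y)\,dx\,dy$.

**Lemma 3.5.** *Let $U$ be an $a$-system. Suppose that $\|U(f)\|\le C\sup_V\|V(f)\|$ for all $f\in L^1(\mathbb R^2)$, where $V$ ranges over the $b$-systems. Then $a=\pm b$.*

*Proof.* Suppose $a\ne\pm b$. Put $g(x)=e^{-x^2}$ and
$$f_R(x,y)=g(x/R)g(y/R)e^{iaxy/2}.$$
For $b\ne0$, the Stone–von Neumann theorem says that every $b$-system is a multiple of $V(x,y)\xi(t)=e^{ib(t+x/2)y}\xi(t+x)$. The operator $V(f_R)$ has the positive kernel
$$k(t,s)=R\,g\Big(\frac{s-t}R\Big)\,\hat g\Big(\frac R2\big((a+b)s+(b-a)t\big)\Big).\tag{3.2}$$
Schur's test bounds its norm by $2\|\hat g\|_1|a^2-b^2|^{-1/2}$. For $b=0$, we have $\sup_V\|V(f_R)\|=\|\hat f_R\|_\infty\le2\|\hat g\|_1/|a|$. In both cases $\|U(f_R)\|$ must stay bounded as $R\to\infty$.

If $a\ne0$, the kernel for $U(f_R)$ is (3.2) with $b=a$. It is at least a constant times $R$ on the rectangle $|s|\le1/R$, $|t|\le R$. So $\|U(f_R)\|\to\infty$, a contradiction.

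If $a=0$, multiply $U$ by a character so that $0$ belongs to its spectrum. This preserves the hypothesis, since the class of $b$-systems is invariant under multiplication by characters. Then $\|U(f_R)\|\ge\iint f_R\to\infty$, again a contradiction. ∎

**Proposition 3.6.** *Every Fourier map $\alpha:H\to G$ with $H$ connected is affine or anti-affine.*

*Proof.* We may assume $\alpha(e)=e$. First suppose that both groups are Lie groups and $H$ is simply connected.

By Proposition 3.4, $\alpha$ is straight. Thus $\alpha(\exp X)=\exp DX$ for a homogeneous map $D:\mathfrak h\to\mathfrak g$. It is continuous, since it equals $\log\circ\,\alpha\circ\exp$ near $0$. Straightness also gives
$$\alpha(xy^{-1}x)=\alpha(x)\alpha(y)^{-1}\alpha(x)$$
for $x,y$ near $e$. Taking $x=\exp tX$, $y=\exp tY$ and $t\to0$, we get $D(2X-Y)=2DX-DY$. So $D$ is linear.

Fix $\ell\in\mathfrak g^*$. For $Z\in\mathfrak h$ and $f\in L^1(\mathfrak h)$, put
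$$V_\varepsilon(Z)=e^{-i\ell(DZ)/\varepsilon}\lambda_H(\exp\varepsilon Z),\qquad V_\varepsilon(f)=\int f(Z)V_\varepsilon(Z)\,dZ.$$
We have $V_\varepsilon(Z)^*=V_\varepsilon(-Z)$ and
$$V_\varepsilon(Z)V_\varepsilon(Z')=e^{i\ell(D[Z,Z'])/2+O(\varepsilon)}V_\varepsilon(Z+Z'+O(\varepsilon)).$$
The errors are $O(\varepsilon)$ in $C^1$ on bounded sets.

Let $\natural$ be twisted convolution for the cocycle $\sigma(Z,Z')=e^{i\ell(D[Z,Z'])/2}$. For $f,f'\in C_c(\mathfrak h)$, a change of variables gives $V_\varepsilon(f)V_\varepsilon(f')=V_\varepsilon(f_\varepsilon)$ with $f_\varepsilon\to f\natural f'$ in $L^1$. Therefore, along an ultrafilter converging to $0$,
$$N(f)=\lim\|V_\varepsilon(f)\|\le\|f\|_1$$
is a C\*-seminorm on $(L^1(\mathfrak h),\natural)$.

Choose a compactly supported $\chi\in A(H)$ equal to $1$ near $e$. Pairing $V_\varepsilon(f)$ with $\chi\cdot(u_\varepsilon\circ\alpha)$, where $u_\varepsilon$ comes from Lemma 3.3, gives
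$$\Big|\int f(Z)\langle U_\ell(DZ)\xi,\eta\rangle\,dZ\Big|\le C\|\xi\|\|\eta\|N(f).$$
A bounded functional on a C\*-algebra is a coefficient of a nondegenerate representation, with the product of the vector norms equal to its norm. Hence
$$\langle U_\ell(DZ)\xi,\eta\rangle=\langle V(Z)\xi',\eta'\rangle,\qquad\|\xi'\|\|\eta'\|\le C\|\xi\|\|\eta\|,$$
for some continuous projective representation $V$ of the vector group $\mathfrak h$ with cocycle $\sigma$.

Substitute $Z=xX+yY$ and apply Lemma 3.5. We obtain
$$\ell\big([DX,DY]-D[X,Y]\big)\cdot\ell\big([DX,DY]+D[X,Y]\big)=0$$
for all $\ell,X,Y$. Both factors are polynomials in $(\ell,X,Y)$, so one vanishes identically. Thus $D$ is the derivative of a homomorphism or anti-homomorphism $H\to G$. This map agrees with $\alpha$ near $e$, hence everywhere by Lemma 2.1(a).

Next let $G$ be arbitrary. The map $\alpha$ takes values in $G_0$, and its composition with each Lie quotient of $G_0$ is a homomorphism or an anti-homomorphism. One alternative holds cofinally, and therefore holds for $\alpha$.

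Finally let $H$ be any connected group. For each identity neighbourhood $V$, choose a splitting $j_V:L_V\times M_V\to H$ with $M_V\subset V$. It is surjective, so every $x\in H$ is a limit of points $x_V\in xM_V\cap j_V(L_V)$. On each $j_V(L_V)$, the map $\alpha$ is multiplicative or anti-multiplicative. One alternative holds cofinally and passes to $H$ by continuity. ∎

**Proof of Theorem A.** Let $\alpha:Y\to G$ be the Fourier map underlying $\Phi\ne0$. By Proposition 3.6, it suffices to prove $Y=H$.

Let $x\in Y$, let $\gamma$ be a one-parameter subgroup, and let $J$ be the component of $0$ in $\{t:x\gamma(t)\in Y\}$. Proposition 3.4, applied in the Lie quotients of $G_0$, shows that
$$\alpha(x\gamma(t))=\alpha(x)c(t)\qquad(t\in J)$$
for a one-parameter subgroup $c$. If $J$ had a finite endpoint $t_0$, choose $u\in A(G)$ with $u(\alpha(x)c(t_0))=1$. Continuity would give $\Phi u(x\gamma(t_0))=1$, so $x\gamma(t_0)\in Y$, a contradiction.

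Thus the nonempty open set $Y$ is right invariant under all one-parameter subgroups. These generate a dense subgroup by (F4), so $Y=H$. The converse and contractivity follow from (F1). ∎

## 4. A local theorem on compact groups

Say that $\beta$ is *locally affine at $k$* if $s\mapsto\beta(k)^{-1}\beta(ks)$ is a local homomorphism. Define *locally anti-affine* similarly.

**Proposition 4.1.** *Let $K$ be a compact group, $D\subset K$ a compact set, and $\beta:D\to H$ a continuous injection. Let $\chi\in C(D)$ equal $1$ on a set $O\subset D$ that is open in $K$. Suppose there is $C$ such that, for every neighbourhood $W$ of $\beta(D)$, some linear map $\Psi_W:A(K)\to A(H)$ satisfies*
$$\|\Psi_W\|\le C,\qquad(\Psi_Wv)\circ\beta=\chi\,v|_D,\qquad\Psi_Wv=0\text{ off }W$$
*for all $v$. Then $\beta$ is locally affine or locally anti-affine at every point of $O$.*

Let $m$ be normalized Haar measure on $K$, and let $\Gamma\subset K\times H$ be the graph of $\beta$. Define $F(k,h)=\chi(k)$ on $\Gamma$ and $F=0$ elsewhere. Put $\iota(k,h)=(k^{-1},h)$.

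For a finite Radon measure $\nu$ on $K\times H$, let $\|\nu\|_*$ be the supremum of its norms in continuous unitary representations. Let $\mathcal J$ consist of those $\nu$ for which the $K$-marginal of $|\nu|$ is at most $c_\nu m$ for some constant $c_\nu$. This is an $\iota$-invariant $*$-ideal of the measure algebra.

Call a linear functional $\omega$ on $\mathcal J$ *adapted to $\beta$* if it is $\|\cdot\|_*$-bounded and
$$\omega(\nu*\nu')=\int F\,d(\nu*\nu')\qquad(\nu,\nu'\in\mathcal J).$$
The same definition applies to $\check\beta(k)=\beta(k^{-1})$, with $F\circ\iota$ in place of $F$.

### 4.1. Splitting the graph

We use two further published results. For a matrix $X=[X_{ij}]$ over a C\*-algebra, write $X^t=[X_{ji}]$ and
$$\|X\|_{rc}=\max\Big\{\Big\|\sum_{i,j}X_{ij}^*X_{ij}\Big\|^{1/2},\ \Big\|\sum_{i,j}X_{ij}X_{ij}^*\Big\|^{1/2}\Big\}.$$

**(F6)** (Haagerup–Pisier [HP, Theorems 0.2 and 0.k].) Every bounded linear map $T$ between C\*-algebras satisfies
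$$\|[T(X_{ij})]\|\le4\|T\|\max\{\|X\|,\|X^t\|,\|X\|_{rc}\}.$$

**(F7)** (Hofmann–Russo [HR].) If the commuting pairs in a compact group have positive Haar measure, the group has an open abelian subgroup.

**Lemma 4.2.** *There are functionals $\omega_\pm$ such that*
$$\int F\,d\nu=\omega_+(\nu)+\omega_-(\iota\nu)\qquad(\nu\in\mathcal J),\tag{4.1}$$
*where $\omega_+$ is adapted to $\beta$, and $\omega_-$ is either zero or adapted to $\check\beta$.*

*Proof.* For each closed identity neighbourhood $V\subset K$, choose a central continuous positive definite function $u_V$, supported in $V$, with $u_V(e)=1$. Expand it over the irreducible representations:
$$u_V=\sum_\pi p_\pi\frac{\operatorname{tr}\pi}{d_\pi},\qquad p_\pi\ge0,\quad\sum_\pi p_\pi=1.$$
Put $w(k,h)=\Psi_W(u_V(k^{-1}\,\cdot))(h)$. Then $|w|\le C$, and $w=F$ outside
$$\big(K\times(W\setminus\beta(D))\big)\ \cup\ \{(k,\beta(x)):k^{-1}x\in V\setminus\{e\}\}.$$
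By regularity of $\nu$, we have $\int w\,d\nu\to\int F\,d\nu$ as $V$ and $W$ shrink. Define
$$\hat\nu(\pi)=\int\bar\pi(k)\otimes\lambda_H(h)\,d\nu(k,h),\qquad
\varphi^\pi(X)=\frac1{d_\pi}\sum_{i,j}\langle X_{ij},\Psi_W\pi_{ij}\rangle$$
for $X\in M_{d_\pi}(VN(H))$. The convergence just proved reads
$$\int F\,d\nu=\lim_{V,W}\sum_\pi p_\pi\varphi^\pi(\hat\nu(\pi)).\tag{4.2}$$

If $K$ has an open abelian subgroup, the degrees $d_\pi$ are bounded by its index. Since $\|\varphi^\pi\|\le Cd_\pi$, we can take $\omega_+(\nu)=\int F\,d\nu$ and $\omega_-=0$.

Suppose it has none. By Schur orthogonality and (F7),
$$\sum_\pi p_\pi d_\pi^{-2}=\iint u_V(xyx^{-1}y^{-1})\,dx\,dy\longrightarrow0.\tag{4.3}$$
By Hölder's inequality, $\sum p_\pi d_\pi^{-1/2}\to0$ as well.

The map $T:VN(H)\to M_{d_\pi}$ given by $T(x)=[\langle x,\Psi_W\pi_{ij}\rangle]$ has norm at most $C$. With $\zeta=d_\pi^{-1/2}\sum e_i\otimes e_i$, we have $\varphi^\pi(X)=\langle[T(X_{ij})]\zeta,\zeta\rangle$. So (F6) and the Hahn–Banach theorem give
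$$\varphi^\pi(X)=\varphi_+^\pi(X)+\varphi_-^\pi(X^t)+\varphi_0^\pi(X),$$
where $\|\varphi_\pm^\pi\|\le4C$ and $|\varphi_0^\pi(X)|\le4C\|X\|_{rc}$.

We need two estimates:
$$\|\hat\nu(\pi)\|_{rc}\le c_\nu d_\pi^{-1/2}\quad(\nu\in\mathcal J),\qquad\|(XY)^t\|\le\|X\|_{rc}\|Y\|_{rc}.\tag{4.4}$$
For the first, take a unit vector $\xi$ and vectors $\eta_{ij}$. Schur orthogonality gives
$$\Big|\sum_{i,j}\langle\hat\nu(\pi)_{ij}\xi,\eta_{ij}\rangle\Big|
\le c_\nu\int_K\Big\|\sum_{i,j}\pi_{ij}(k)\eta_{ij}\Big\|\,dk
\le c_\nu d_\pi^{-1/2}\Big(\sum_{i,j}\|\eta_{ij}\|^2\Big)^{1/2}.$$
The same argument applies to the adjoints. For the second, apply Cauchy–Schwarz to
$$\langle(XY)^t\xi,\eta\rangle=\sum_{i,j,k}\langle Y_{kj}\xi_i,X_{ik}^*\eta_j\rangle.$$

Along an ultrafilter refining the net of pairs $(V,W)$, define
$$\omega_+(\nu)=\lim\sum_\pi p_\pi\varphi_+^\pi(\hat\nu(\pi)),\qquad
\omega_-(\nu)=\lim\sum_\pi p_\pi\varphi_-^\pi(\hat\nu(\bar\pi)).$$
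Both are $\|\cdot\|_*$-bounded. By (4.3) and (4.4), the terms $\varphi_0^\pi$ contribute nothing to (4.2). Since $\widehat{\iota\nu}(\bar\pi)=\hat\nu(\pi)^t$, this proves (4.1).

For $\nu,\nu'\in\mathcal J$, (4.4) also gives
$$\|\widehat{\iota(\nu*\nu')}(\pi)\|\le c_\nu c_{\nu'}/d_\pi.$$
Hence both $\omega_+$ and $\omega_-$ vanish on $\iota(\nu*\nu')$. Applying (4.1) to $\nu*\nu'$ and to $\iota(\nu*\nu')$ shows that they are adapted as claimed. ∎

### 4.2. From an adapted functional to local homomorphisms

For compact $E\subset O$, let $\mu_E\in\mathcal J$ be the image of $m|_E$ under $k\mapsto(k,\beta(k))$.

**Lemma 4.3.** *Suppose $\omega$ is adapted to $\beta$, and let $U$ be the set of points of $O$ where $\beta$ is locally affine. Then $U$ is closed in $O$, and $\omega(\mu_E)=0$ for every compact $E\subset O\setminus U$.*

*Proof.* Write $\omega(\nu)=\langle\rho(\nu)\xi,\eta\rangle$ for a nondegenerate representation $\rho$ of the C\*-completion of $\mathcal J$. By compressing successively to cyclic subspaces, we may assume that both $\xi$ and $\eta$ are cyclic. Since $\mathcal J$ is an ideal, $\rho$ extends to the whole measure algebra. Write $\rho(\gamma)$ for $\rho(\delta_\gamma)$. This group representation need not be continuous.

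*Step 1: a zero–one law.* Let $\theta$ be a local homomorphism from $K$ to $H$. Its graph over a sufficiently small symmetric neighbourhood generates a subgroup $S\subset K\times H$. The graphs over smaller neighbourhoods form a base at $e$ for a group topology on $S$, since conjugation by each generator preserves the filter they generate. In this topology $S$ is locally compact and $\sigma$-compact, the inclusion into $K\times H$ is continuous, and the projection $p:S\to K$ is a local isomorphism. In particular, $C_c(S)$ maps into $\mathcal J$.

Let $P_\theta$ be the projection onto the closed span of the ranges of the operators $\rho(\phi)$, $\phi\in C_c(S)$. It is the strong limit of $\rho$ along an approximate identity in $C_c(S)$. The group $S$ acts continuously on its range, and $\rho(\phi)=\int_S\phi(s)\rho(s)P_\theta\,ds$. Put
$$f_\theta(\gamma)=\langle\rho(\gamma)P_\theta\xi,\eta\rangle.$$
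Applying adaptedness to $\delta_\gamma*\phi*\phi'$, with $\phi,\phi'\in C_c(S)$, shows that for every $\gamma\in K\times H$,
$$F(\gamma s)=f_\theta(\gamma s)\quad\text{for almost every }s\in S.\tag{4.5}$$
There is an identity neighbourhood $S_\theta\subset S$ such that $|f_\theta(\gamma s)-f_\theta(\gamma)|<1/2$ for all $\gamma$ and all $s\in S_\theta$. Over $O$, the function $F$ is the indicator of the closed set $\Gamma$. Thus (4.5) implies:

**(Z)** Let $\gamma=(k,\beta(k))$, and let $S_1\subset S_\theta$ be an open identity neighbourhood with $kp(S_1)\subset O$. If $\gamma s\in\Gamma$ for a set of $s\in S_1$ of positive measure, then $\gamma S_1\subset\Gamma$.

Define
$$U_\theta=\{k\in O:\beta(ks)=\beta(k)\theta(s)\text{ for all }s\text{ near }e\}.$$
This set is closed in $O$. Indeed, if points of $U_\theta$ converge to $k\in O$, then (Z) eventually applies to them with one fixed $S_1$, and the inclusion passes to the limit.

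*Step 2: only finitely many germs occur.* If $k\in U_\theta$, then (4.5) gives $f_\theta(k,\beta(k))=1$. Hence
$$\|P_\theta\xi\|\,\|\eta\|\ge1.\tag{4.6}$$
We claim that $P_\theta P_{\theta'}=0$ when $\theta$ and $\theta'$ have different germs.

Work in a sufficiently small identity neighbourhood $V\subset K$. If $t_1,t_2\in V$ lie in the same level set of $t\mapsto\theta(t)^{-1}\theta'(t)$, then $\theta(t_2t_1^{-1})=\theta'(t_2t_1^{-1})$. By Steinhaus's theorem, every such level set is null.

Fix $\gamma,\gamma'\in K\times H$, and consider the pairs $(s,t)\in V\times V$ with
$$\gamma\,(st,\theta(s)\theta'(t))\,\gamma'\in\Gamma.$$
Because $\Gamma$ is a graph, fixing $z=st$ prescribes the value of $\theta(s)\theta'(t)=\theta(z)\theta(t)^{-1}\theta'(t)$. So these pairs form a null set.

Let $S'$ be the group associated with $\theta'$. If $\phi\in C_c(S)$ and $\phi'\in C_c(S')$ have small supports, Fubini's theorem now gives
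$$\omega(\nu*\phi*\phi'*\nu')=0\qquad(\nu,\nu'\in\mathcal J).$$
Cyclicity of $\xi$ and $\eta$ yields $\rho(\phi)\rho(\phi')=0$, and the claim follows.

By (4.6), at most $\|\xi\|^2\|\eta\|^2$ germs have $U_\theta\ne\varnothing$. Therefore $U=\bigcup U_\theta$ is closed in $O$.

*Step 3: nonzero mass produces a germ.* Suppose $E\subset O$ is compact and $\omega(\mu)\ne0$, where $\mu=\mu_E$. We show that $E$ meets $U$.

In a C\*-algebra, $\mu$ is a limit of elements $\mu\,q(\mu^*\mu)$ with $q$ a polynomial and $q(0)=0$. Hence $\int F\,d(\mu*\nu*\mu)\ne0$ for some $\nu\in\mathcal J$. By Fubini's theorem, there is $(k_0,h_0)$ for which the compact set
$$Q=\{(x,y)\in E\times E:xk_0y\in D,\ \beta(xk_0y)=\beta(x)h_0\beta(y)\}$$
has positive measure. So does $R=\{(y,xk_0y):(x,y)\in Q\}$. If both $(y,z)$ and $(ys,zs)$ lie in $R$, then
$$\beta(y)^{-1}\beta(ys)=\beta(z)^{-1}\beta(zs).\tag{4.7}$$

We now use a majority argument of the kind familiar from linearity testing [BLR]. Approximating $R$ by finite disjoint unions of rectangles, choose a Borel rectangle $E_1\times E_2$ of positive measure, with $E_1\subset E$, in which $R$ has density greater than $0.9$. Translation is continuous in $L^1$. So for all $s$ in some identity neighbourhood $V$, the set $R\cap R(s,s)^{-1}$ also has density greater than $0.9$ there, and $m(E_1s\,\triangle\,E_1)<0.1\,m(E_1)$.

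Fixing a suitable $z$ in (4.7), we find for each $s\in V$ an element $\theta(s)\in H$ such that
$$E(s)=\{y\in E_1:ys\in E,\ \beta(ys)=\beta(y)\theta(s)\}$$
has measure greater than $0.9\,m(E_1)$. If $s,t,st\in V$, then $E(s)\cap E(st)\cap E(t)s^{-1}$ is nonempty. This gives $\theta(st)=\theta(s)\theta(t)$. Uniform continuity of $\beta$ on $E$ gives $\theta(s)\to e$ as $s\to e$. Thus $\theta$ is a local homomorphism.

Choose a small open identity neighbourhood $S_1\subset S_\theta$ with $p(S_1)\subset V$ and $Ep(S_1)\subset O$. By Fubini's theorem, some $y\in E_1$ belongs to $E(p(s))$ for a set of $s\in S_1$ of positive measure. By (Z), $y\in U_\theta$. ∎

**Proof of Proposition 4.1.** Take $\omega_\pm$ from Lemma 4.2. Let $U_+$ be the set of locally affine points of $O$. Let $U_-$ be the set of locally anti-affine points if $\omega_-\ne0$, and the empty set otherwise.

Lemma 4.3, applied to $\beta$ and, when $\omega_-\ne0$, to $\check\beta$, shows that $O\setminus(U_+\cup U_-)$ is open. It also shows that every compact subset $E$ of this set satisfies
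$$m(E)=\int F\,d\mu_E=\omega_+(\mu_E)+\omega_-(\iota\mu_E)=0.$$
The open set is therefore empty. ∎

## 5. Isomorphisms

**Proof of Theorem B.** By (F1) and (F3), $\Phi$ is composition with a Fourier homeomorphism $\alpha:H\to G$. After translating, it suffices to prove $(\ast)$ at $e$, assuming $\alpha(e)=e$.

Put $\beta=\alpha^{-1}$. By Proposition 3.6, $\alpha$ maps each component of $H$ affinely or anti-affinely onto a component of $G$. So $\beta$ is affine or anti-affine on each component, and in particular it is straight. Fix a splitting $j:L\times M\to G$ and put $b=\beta\circ j$.

*Step 1: one Lie direction at a time.* Let $X\ne0$ generate a closed one-parameter subgroup of $L$. We claim that
$$b_X(t,m)=b(\exp tX,m)$$
is a homomorphism or an anti-homomorphism on $\mathbb R\times M_X$, for some open subgroup $M_X\subset M$.

The kernel of $j$ is discrete and meets the compact group $M$ trivially. Hence $j$ is injective on $N\times M$ for some open identity neighbourhood $N\subset L$. The map $b$ takes $N\times M$ homeomorphically onto an open subset of $H$, and its inverse there, $j^{-1}\circ\alpha$, is Fourier.

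Choose $0<\delta<1$ so that $t\mapsto\exp tX$ embeds $[-3\delta,3\delta]$ in $N$. Put $I=\exp([-\delta,\delta]X)$. Let $\chi$ be smooth, supported in $(-\delta,\delta)$, and equal to $1$ near $0$. The functions $\chi(t)e^{int}$, $n\in\mathbb Z$, are uniformly bounded in the Fourier algebra of the line or circle $\exp\mathbb RX$. By (F2), there is a bounded family $a_n\in A(L)$ with
$$a_n(\exp tX)=\chi(t)e^{int}\qquad(|t|\le3\delta).$$
For a compact identity neighbourhood $V\subset L$, put
$$c_V(l)=\frac{|lIV\cap I^2V|}{|IV|}.$$
This function equals $1$ on $I$ and is supported in $I^2VV^{-1}I$. Since two left translates of $I$ cover $I^2$,
$$\|c_V\|_{A(L)}\le(|I^2V|/|IV|)^{1/2}\le\sqrt2.$$

Let $K=(\mathbb R/2\pi\mathbb Z)\times M$, so that $A(K)=\ell^1(\mathbb Z;A(M))$. The linear maps
$$\sum_ne^{int}\otimes v_n\longmapsto\sum_na_nc_V\otimes v_n$$
are uniformly bounded from $A(K)$ to $A(L\times M)$. For small $V$, their values are supported in any prescribed neighbourhood of $I^3\times M$. Compose these functions with $j^{-1}\circ\alpha$ and extend by zero. The supports lie in one fixed compact subset of $b(N\times M)$, so the resulting maps into $A(H)$ are uniformly bounded.

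These maps satisfy the hypotheses of Proposition 4.1 for $b_X$ on $D=[-3\delta,3\delta]\times M$. Hence $b_X$ is a local homomorphism or anti-homomorphism. It is straight on $\mathbb R\times M$, so Lemma 2.1(b) proves the claim.

If $L$ is trivial, then $M$ is open. In that case Proposition 4.1 applies directly with $K=D=O=M$, and Lemma 2.1(b) finishes the proof. Assume from now on that $L$ is nontrivial.

*Step 2: a product formula.* A one-parameter subgroup of a Lie group is either closed or has a torus as its closure. The Lie algebra of a torus is spanned by generators of circles. So the Lie algebra of $L$ has a basis $X_1,\dots,X_n$ to which Step 1 applies. Put
$$M_1=\bigcap_iM_{X_i},\qquad\theta_1(l)=b(l,e),\qquad\theta_2(m)=b(e,m)\quad(m\in M_1).$$
Each $\theta_i$ is a homomorphism or an anti-homomorphism.

For fixed $m\in M_1$, each of the three maps
$$l\mapsto\theta_1(l),\qquad l\mapsto\theta_2(m)^{-1}b(l,m),\qquad l\mapsto b(l,m)\theta_2(m)^{-1}$$
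is a homomorphism or anti-homomorphism $L\to H_0$. By Step 1, they agree on every $\exp\mathbb RX_i$. In each Lie quotient of $H_0$ they therefore have the same derivative, so they agree near $e$, and then everywhere by Lemma 2.1(a). Consequently
$$b(l,m)=\theta_1(l)\theta_2(m)=\theta_2(m)\theta_1(l)\qquad(l\in L,\ m\in M_1).\tag{5.1}$$

*Step 3: the two factors can be given the same type.* If $\theta_1$ and $\theta_2$ are both homomorphisms, or both anti-homomorphisms, then (5.1) shows that $\beta$ has that type on the open subgroup $j(L\times M_1)$. This proves $(\ast)$.

Otherwise, replacing $\alpha(h)$ by $\alpha(h^{-1})$ if necessary, assume that $\theta_1$ is a homomorphism and $\theta_2$ an anti-homomorphism. If $M_1$ has an open abelian subgroup, restrict to it and we are in the previous case. So assume it has none. By (4.3), the irreducible representations of $M_1$ then have unbounded degrees.

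The map $j'(l,m)=b(l,m^{-1})$ is a homomorphism, and $\alpha j'(l,m)=j(l,m^{-1})$. Thus $(l,m)\mapsto(l,m^{-1})$ is Fourier on $L\times M_1$. Composing with inversion, so is $(l,m)\mapsto(l^{-1},m)$.

For compactly supported $\chi\in A(L)$, define $R_\chi u(l)=\chi(l)u(l^{-1})$. We have shown that $R_\chi\otimes\mathrm{id}$ is bounded on $A(L\times M_1)$. Since
$$VN(L\times M_1)=\prod_{\pi\in\widehat{M_1}}VN(L)\otimes M_{d_\pi}$$
and the $d_\pi$ are unbounded, $R_\chi$ is completely bounded. Therefore $R_\chi\otimes\mathrm{id}$ is bounded on the operator projective tensor product $A(L)\widehat\otimes A(L)=A(L\times L)$ [ER].

As $\chi$ is arbitrary, $(l,l')\mapsto(l^{-1},l')$ is a Fourier map of the connected group $L\times L$. By Proposition 3.6 it is a homomorphism or an anti-homomorphism. Either alternative forces $L$ to be abelian. Then $\theta_1$ is also an anti-homomorphism, and $(\ast)$ follows as before.

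Finally, $\alpha$ restricts to a topological isomorphism or anti-isomorphism between open subgroups. In the latter case, composing with inversion gives an isomorphism. ∎

**Proof of Corollary C.** (1) A connected group has no proper open subgroup. So the homeomorphism in Theorem B is affine or anti-affine, and such a homeomorphism induces an isometry of Fourier algebras.

(2) If $H/H_0$ is compact, every open subgroup has finite index, and finitely many of the cosets in $(\ast)$ cover $H$. Intersect the corresponding subgroups.

Conversely, a homeomorphism of the stated kind matches finite partitions of $H$ and $G$ into open cosets. Each Fourier algebra is the direct sum of its ideals supported on these cosets, and composition identifies corresponding ideals.

(3) Necessity is Theorem B. Suppose a homeomorphism satisfying $(\ast)$ exists.

If $H/H_0$ is compact, use the partitions from (2), say into $n$ cosets. All the subgroups involved are isomorphic to one group $H_1$. By (F3), both algebras are isomorphic to $S_0(H_1)^n$.

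Otherwise, choose isomorphic open subgroups $G_1\subset G$ and $H_1\subset H$ that are compact modulo their identity components. They are $\sigma$-compact and have infinite index. Each index therefore equals the least cardinality of a cover of the ambient group by compact sets. Since $G$ and $H$ are homeomorphic, the indices agree, and (F3) gives $S_0(G)\cong S_0(H)$. ∎

## 6. Failure of the global piecewise description

**Proof of Theorem D.** For (2), let $G=\mathbb F_2^{\mathbb N}\times\mathbb F_2^{\mathbb N}$, with the product topology and the multiplication
$$(a,b)(a',b')=(a+a',\,b+b'+\sigma(a,a')),\qquad\sigma(a,a')_j=a_j\sum_{i<j}a'_i.$$
Since $\sigma$ is continuous and bilinear, this is a compact metrizable two-step nilpotent group. Put $s_i=(e_i,0)$ and $z_i=(0,e_i)$.

For (1), take the subgroup of finitely supported pairs, with the discrete topology, and let $G$ be its quotient by $\{(0,b):\sum_jb_j=0\}$. This group is countable and locally finite. In it, all the $z_i$ become one nontrivial element.

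In both groups the $z_i$ are central, and
$$s_i^2=z_i^2=e,\qquad s_js_i=z_js_is_j\quad(i<j).$$
Let $G_d$ denote $G$ with the discrete topology. Define $\alpha:G_d\to G$ by interchanging $s_i$ and $z_is_i$ for every $i$, and fixing all other elements.

*The map $\alpha$ induces a homomorphism.* In an irreducible unitary representation $\pi$, each $\pi(z_i)$ is $\pm1$. The self-adjoint unitaries $\pi(s_i)$ with $\pi(z_i)=-1$ anticommute in pairs. A real linear combination of them therefore has norm equal to the $\ell^2$-norm of its coefficients. For finitely supported complex $(c_i)$, it follows that
$$\Big\|\sum_ic_i\big(\pi(s_i)-\pi(z_is_i)\big)\Big\|\le2\sqrt2\,\|c\|_2.$$
By duality, every $u\in A(G)$ satisfies
$$\sum_i|u(s_i)-u(z_is_i)|^2\le8\|u\|^2.$$
Thus $\|u\circ\alpha-u\|_{\ell^2(G)}\le4\|u\|$. Since $\ell^2(G)$ embeds contractively in $A(G_d)$, composition with $\alpha$ is a homomorphism $A(G)\to B(G_d)$ of norm at most $5$. In case (1), it maps $A(G)$ into itself and is its own inverse.

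*The map $\alpha$ is not mixed piecewise affine.* Suppose it were. Some piece $Y$ would contain infinitely many $s_i$. This piece is a Boolean combination of finitely many cosets. By Ramsey's theorem, we may pass to an infinite set of these indices such that each of the cosets contains all or none of the $s_i$, and all or none of the products
$$x=s_{i_1}s_{i_2}s_{i_3}s_{i_4}s_{i_5},\qquad i_1<\dots<i_5.$$

A coset containing all the $s_i$ contains these products, since $s_i=s_i^{-1}$. Conversely, suppose a coset $cS$ contains all the products. Varying the last index shows that $s_as_b\in S$ for all sufficiently large indices $a,b$ in our set. Hence, for large indices,
$$s_{i_1}=x(s_{i_5}s_{i_4})(s_{i_3}s_{i_2})\in cS.$$
The products and the $s_i$ therefore belong to exactly the same cosets. In particular, the products lie in $Y$.

Write $x=s_{i_1}s_{i_2}^{-1}s_{i_3}s_{i_4}^{-1}s_{i_5}$. If $\alpha|_Y$ extends to an affine map, then
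$$\alpha(x)=z_{i_1}z_{i_2}z_{i_3}z_{i_4}z_{i_5}\,x.$$
If it extends to an anti-affine map, then
$$\alpha(x)=z_{i_1}\cdots z_{i_5}\,s_{i_5}\cdots s_{i_1}=z_{i_1}z_{i_3}z_{i_5}\,x.$$
In both groups, each of these values differs from $x$. But $\alpha(x)=x$ by definition, a contradiction. ∎
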